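\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\OO}{{\mathbf O}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\const}{\operatorname{const.}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[K\"ahler-Ricci flow on surfaces of general type]
{Long-time asymptotics of K\"ahler-Ricci flow on surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

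\begin{abstract}
We find the long-time asymptotics, to all orders, of every K\"ahler-Ricci flow on a minimal surface of general type, along with the optimal rate at which flows in the same K\"ahler class approach each other. There are similar results in higher dimension when the canonical model has isolated conical singularities.
\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

On a minimal surface of general type, a K\"ahler-Ricci flow $g(t)$ exists for all positive time, and $t^{-1}g(t)$ converges to a K\"ahler-Einstein orbifold. The rescaling crushes the $(-2)$-curves, so this limit does not see the region where the curvature is largest. Lott \cite{Lott} gave a model for the whole geometry of certain such flows, in which static Eguchi-Hanson spaces are attached to an expanding orbifold. In this paper we treat every surface and every initial metric. We begin with the statements.

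We identify a K\"ahler metric $g$ with its form $\omega$ and write the flow as $\partial_t\omega=-\Ric(\omega)$. Metrics $g_1$ and $g_2$ are called $K$-biLipschitz if $K^{-1}g_1\le g_2\le Kg_1$. Let $\pi:M\to X$ be the map to the canonical model, and let $\omega_{KE}$ be the orbifold metric on $X$ with $\Ric(\omega_{KE})=-\omega_{KE}$ \cite{Kobayashi}. The weight $\rho\ge1$ below is comparable to one plus the time-$t$ distance from the exceptional set of $\pi$, or to $\sqrt t$ if this set is empty.

\begin{theorem} \label{thm1}
Let $M$ be a minimal complex surface of general type and let $\alpha$ be a K\"ahler class on $M$. There is a model flow $g_{mod}(t)$, given for large $t$ by (\ref{3.1}), so that
\begin{itemize}
\item $[\omega_{mod}(t)]=\alpha-2\pi t\,c_1(M)$, and
\item For every K\"ahler metric $g(0)$ in $\alpha$, the K\"ahler-Ricci flow $g(t)$ is $K(t)$-biLipschitz to $g_{mod}(t)$, with $K(t)=1+O(t^{-1})$. Moreover, for all $k\ge0$,
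\begin{equation} \label{1.1}
|\nabla^k(g(t)-g_{mod}(t))|\le C_k\,t^{-1}\rho^{-k},
\end{equation}
where norms and derivatives are those of $g_{mod}(t)$.
\end{itemize}
\end{theorem}

For each singular point $x\in X$, the model contains a large piece of a Ricci flat ALE space $(Y_x,g_{Y_x})$. It is Kronheimer's metric \cite{Kronheimer} on the minimal resolution of the singularity in which each exceptional curve has the area prescribed by $\alpha$.

\begin{corollary} \label{cor1}
In the setting of Theorem \ref{thm1}, as $s\to\infty$ the flows $g(s+\cdot)$ near $\pi^{-1}(x)$ converge smoothly to the static flow $g_{Y_x}$, after pulling back by biholomorphisms. Furthermore,
\[
\max_M|\Rm(g(t))|=\max_x\max_{Y_x}|\Rm(g_{Y_x})|+O(t^{-1}).
\]
Uniformly on $M$, we have $|\Ric|=O(t^{-1})$ and $\tr_\omega\Ric=-2t^{-1}+O(t^{-2})$.
\end{corollary}

The model is the beginning of a complete expansion. Apart from cutoff functions, an {\em inner term} is $t^{-c}(\log t)^l$ times a fixed function on some $Y_x$, and an {\em outer term} is $t^{-c}(\log t)^l$ times a fixed function on the regular part $X_{reg}$ of $X$. Precise definitions are in Section \ref{sect3}.

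\begin{theorem} \label{thm2}
Let $g(t)$ be as in Theorem \ref{thm1}. For every $N$, there is a finite sum $u^{(N)}$ of inner and outer terms so that (\ref{1.1}) holds with $\omega_{mod}+\ddb u^{(N)}$ in place of $\omega_{mod}$, and $t^{-N}$ in place of $t^{-1}$.
\end{theorem}

Here $u^{(N)}$ depends on $g(0)$. The next theorem says exactly how well one can do with a model that depends only on the K\"ahler class. Let $\lambda_1$ be the smallest positive eigenvalue of $-\triangle_{KE}=-\tr_{\omega_{KE}}\ddb$ on the orbifold $X$.

\begin{theorem} \label{thm3}
Let $M$ and $\alpha$ be as in Theorem \ref{thm1}.
\begin{enumerate}
\item There is a finite sum $u^\alpha$ of inner and outer terms so that for every $g(0)$ in $\alpha$, (\ref{1.1}) holds with $\omega_{mod}+\ddb u^\alpha$ in place of $\omega_{mod}$, and $t^{-1-\lambda_1}$ in place of $t^{-1}$. In particular, any two flows starting in $\alpha$ are $\left(1+O(t^{-1-\lambda_1})\right)$-biLipschitz.
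\item This rate is optimal. Every K\"ahler metric $g(0)$ in $\alpha$ is a smooth limit of K\"ahler metrics $g'(0)$ in $\alpha$ for which
\[
\liminf_{t\to\infty}\;t^{1+\lambda_1}\max_M|g'(t)-g(t)|_{g(t)}>0.
\]
\end{enumerate}
\end{theorem}

In higher dimension, $X$ carries a singular K\"ahler-Einstein metric with bounded local potentials \cite{EGZ}. We call $X$ {\em conical} if each singular point has a neighborhood that is biholomorphic to a neighborhood of the vertex in a Calabi-Yau cone $\CC$ with smooth link, in such a way that $|\nabla^k(g_{KE}-g_\CC)|=O(r^{\nu-k})$ for some $\nu>0$ and all $k$. Here $r$ is the radius. By work of J. Zhang \cite[Theorem 1.4 and the remark after it]{JZhang}, extending Hein and Sun \cite{HeinSun}, the condition on the metric is automatic for a suitable choice of biholomorphism. Threefolds with ordinary double points are examples.

\begin{theorem} \label{thm4}
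Let $M$ be a compact K\"ahler manifold of dimension $n\ge2$ with $K_M$ nef and big, whose canonical model is conical. Then Theorems \ref{thm2} and \ref{thm3} hold for $M$, and Theorem \ref{thm1} holds with $t^{-\mu}$ in place of $t^{-1}$, for some $\mu>0$. If the singularities are quotient singularities then one can take $\mu=1$.
\end{theorem}

We now explain the proofs. The exceptional curves keep their areas under the flow, while the rest of $M$ expands. Lott's way to reconcile these is to pull back a fixed ALE metric by dilations $z\mapsto\sqrt t\,z$, and our model uses this idea. To reach all K\"ahler classes we add a harmonic $(1,1)$-form on $X$. We then correct the model, alternately on $X$ and on the ALE spaces, until it solves the flow equation up to an error $O(t^{-\infty})$.

The main issue is to compare this approximate solution with an arbitrary flow, which need not start anywhere near it. Since the error is integrable in time, the relative K\"ahler potential is bounded. Since the {\em unnormalized} model has bounded curvature, a bounded potential forces the two metrics to be uniformly equivalent. Limits at the exceptional set are then eternal flows with bounded potential. Their scalar curvature is nonnegative, so the potential is concave in time and hence static. A Liouville theorem identifies the limit. From there on the analysis is linear, and the initial metric enters the expansion through the modes $t^{-\lambda}\phi_\lambda$, where $\phi_\lambda$ is an eigenfunction on $X$.

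The closest earlier result is \cite[Theorem 1]{Lott}. It assumes that all of the isotropy groups are ${\mathbb Z}_2$, that the K\"ahler class is in the span of $c_1(M)$ and the exceptional curves, and that the flow equals the model at some late time. It gives $K(t)=1+O(t^{-\frac23+\epsilon})$, without higher derivatives. For complex hyperbolic $X$ and similar initial data, \cite[Theorem 2]{Lott} has the rate $t^{-2+\epsilon}$, using higher order corrections on the caps. Our Theorem \ref{thm1} answers the first four questions in \cite[Section 1]{Lott}, and Theorem \ref{thm4} answers part of the sixth. We do not use the theorems of \cite{Lott}. That paper, like the construction of nonK\"ahler flows by Deruelle and Ozuch \cite{DO}, produces solutions by a fixed point method following Brendle and Kapouleas \cite{BK}.

For arbitrary initial metrics, the convergence of $t^{-1}g(t)$ was known away from the exceptional set \cite{TianZhang} and in the Gromov-Hausdorff sense \cite{GSW,Wang}. The scalar curvature was known to be $O(t^{-1})$ \cite{ZZhang}, and the full curvature was known not to be $O(t^{-1})$ when $X$ is singular \cite{TosattiZhang}. Wondo and Zhang \cite{WZ} used the maximum principle to compare a flow with a type-III flow, and the first part of Section \ref{sect5} is in a similar spirit. Our expansions use Melrose's framework \cite{Mazzeo,Melrose}. Benabida \cite{Benabida} applied it to the static problem of Calabi-Yau metrics on crepant resolutions.

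We leave open the following questions.
\begin{enumerate}
\item What happens in dimension $n\ge3$ when $X$ is not conical? In particular, does the curvature stay bounded?
\item Is a flow determined by its asymptotic expansion?
\item Is there a similar description for elliptic surfaces, as asked in \cite{Lott}?
\end{enumerate}

The paper is organized as follows. Section \ref{sect2} describes the pieces of the model and Section \ref{sect3} glues them. Section \ref{sect4} constructs approximate flows to infinite order. Section \ref{sect5} shows that an arbitrary flow approaches them. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sect6}, Theorem \ref{thm3} in Section \ref{sect7} and Theorem \ref{thm4} in Section \ref{sect8}.

\section{Background} \label{sect2}

In this section we set up the potential flow, describe the two pieces of the model and solve the linear equations on each piece.

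Until Section \ref{sect8}, $M$ is a compact K\"ahler manifold of dimension $n\ge2$ with $K_M$ nef and big, and $X$ has isolated quotient singularities. The latter is automatic if $n=2$. To simplify the notation, we assume that there is exactly one singular point $x$. If there are several then each local construction is done at all of them, and if there is none then the local constructions are omitted. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that is one on $[0,1]$ and zero on $[2,\infty)$.

\subsection{Potential flow}
We write $\triangle_\omega=\tr_\omega\ddb$ and $R=\tr_\omega\Ric$. Suppose that $\omega_{mod}(t)$, $t\ge T$, is a family of K\"ahler forms with
\begin{equation} \label{2.1}
\partial_t\omega_{mod}+\Ric(\omega_{mod})=\ddb f.
\end{equation}
Put
\begin{equation} \label{2.2}
\EE(u)=\partial_tu-\log\frac{(\omega_{mod}+\ddb u)^n}{\omega_{mod}^n}+f.
\end{equation}
Any K\"ahler-Ricci flow in the classes $[\omega_{mod}(t)]$ is $\omega_{mod}+\ddb u$ for a solution $u$ of $\EE(u)=0$, which is unique up to a constant. If two functions $u$ and $u'$ give metrics $g$ and $g'$ then
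\begin{equation} \label{2.3}
\EE(u)-\EE(u')=\left(\partial_t-A^{i\overline j}\partial_i\overline\partial_j\right)(u-u'),
\qquad A=\int_0^1(sg+(1-s)g')^{-1}\,ds.
\end{equation}

\subsection{The orbifold and the ALE space}
A neighborhood of $x$ is a ball $\{|z|<3r_0\}$ in $\CC=\C^n/\Gamma$, where $\Gamma\subset SU(n)$ is nontrivial and acts freely off the origin. Put $\omega_\CC=\ddb|z|^2$. As in \cite[Section 4]{Lott} we use Bochner coordinates, in which
\begin{equation} \label{2.4}
\omega_{KE}=\ddb\phi_{KE},\qquad\phi_{KE}=|z|^2+O(|z|^4),\qquad
\omega_{KE}^n=e^{\phi_{KE}}\omega_\CC^n.
\end{equation}
Let $U\subset M$ be the preimage of the ball. Outside of $U$ we set $|z|=3r_0$. Put $\sigma_0=\chi(|z|/r_0)$.

Attaching the rest of $\CC$ to $U$ gives a crepant resolution $Y\to\CC$. We write $w$ for the cone coordinate on $Y$. The vector field $V=\frac12|w|\,\partial_{|w|}$ extends to a real holomorphic vector field on $Y$. To see this, contract it with the holomorphic volume form, which has no zeros on $Y$, and use the fact that holomorphic forms on the regular part of a klt variety extend to a resolution \cite[Theorem 1.4]{GKKP}. Let $\delta_t:U\to Y$ be the time-$\log t$ flow of $V$, so that $\delta_t$ is given by $w=\sqrt t\,z$ off the exceptional set.

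Asymptotic estimates on $X$ and $Y$ are understood to include the corresponding scale invariant estimates for all derivatives.

\begin{lemma} \label{lem1}
Given a K\"ahler class $\alpha$ on $M$, there are the following objects.
\begin{enumerate}
\item A closed real orbifold $(1,1)$-form $\beta$ on $X$ that represents $\alpha$ on $X_{reg}$ and has constant trace $s_\beta$ with respect to $\omega_{KE}$. For $|z|\le r_0$ it equals $\ddb\phi_\beta$, with $\phi_\beta=O(|z|^2)$.
\item A Ricci flat K\"ahler form $\omega_Y$ on $Y$ that represents $\alpha$ on $U$ and satisfies $\omega_Y^n=\omega_\CC^n$. For $|w|$ at least some $R_0$, it equals $\ddb(|w|^2+\psi_Y)$, with $\psi_Y=O(|w|^{2-2n})$.
\item A smooth function $h$ on $Y$ with ${\mathcal L}_V\omega_Y=\ddb h$, and $h=|w|^2+V\psi_Y$ for $|w|\ge R_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a K\"ahler form $\omega_0$ in $\alpha$. Its lift to the punctured ball in $\C^n$ extends over the origin as a closed positive current. Hence $\omega_0=\ddb\psi_0$ for $0<|z|<3r_0$, with $\psi_0$ smooth and $\Gamma$-invariant. The form $\beta_0=\omega_0-\ddb(\sigma_0\psi_0)$ on $X_{reg}$ vanishes for $|z|\le r_0$. Let $s_\beta$ be the average of its trace. Solve $\triangle_{KE}\phi_\beta=s_\beta-\tr\beta_0$ with $\phi_\beta(x)=0$, and put $\beta=\beta_0+\ddb\phi_\beta$. Since $\Gamma$ fixes no nonzero linear function, $\phi_\beta=O(|z|^2)$.

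The form $\theta=\omega_0-\ddb((1-\sigma_0)\psi_0)$ on $U$ extends by zero to $Y$. Let $\Theta$ be a smooth convex nondecreasing function that vanishes near zero and has slope one on $[r_0^2/2,\infty)$. For large $\Lambda$, the form $\theta+\Lambda\ddb\Theta(|w|^2)$ is K\"ahler. After pulling it back by a dilation, which preserves its class, it equals $\omega_\CC$ near infinity. Joyce's theorem \cite[Theorem 3.3]{Joyce} says that the class of an ALE K\"ahler metric on $Y$ contains a unique Ricci flat one, and that the latter has the asymptotics stated in (2).

A pluriharmonic function on the end of $Y$ is the real part of a holomorphic function, because the link has $b_1=0$. By the Hartogs theorem it extends to $Y$. Applying this and the maximum principle to $\log(\omega_Y^n/\omega_\CC^n)$, which tends to zero, gives $\omega_Y^n=\omega_\CC^n$. Finally, $\HH^1(Y;{\mathcal O}_Y)=0$ since the singularity is rational. Hence the exact $(1,1)$-form ${\mathcal L}_V\omega_Y$ equals $\ddb h$ for some $h$. On the end, $h-|w|^2-V\psi_Y$ is pluriharmonic, and we subtract its extension from $h$.
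\end{proof}

\subsection{Linear equations on the two pieces}
A {\em monomial of degree $m\in\R$} on $\CC$ is $|z|^m(\log|z|)^l$ times a smooth function on the link, where $l$ is a nonnegative integer. A smooth function on $X_{reg}$ is {\em polyhomogeneous of order $\ge m$} if it has an asymptotic expansion at $x$ in monomials of degree $\ge m$. A smooth function on $Y$ is {\em polyhomogeneous of growth $\le m$} if it has an asymptotic expansion at infinity in monomials of degree $\le m$.

Separation of variables gives two standard facts. First, $\triangle_\CC$ maps the finite sums of monomials of degree $m+2$ onto those of degree $m$. Second, suppose that $\psi$ is bounded by a power of the radius at one end of the cone, and that $\triangle_\CC\psi$ has an expansion there with a remainder of order $m$. Then $\psi$ has an expansion with a remainder of order $m+2$, up to an arbitrarily small loss. We refer to repeated use of the second fact as {\em bootstrapping}. For example, the equation $\omega_Y^n=\omega_\CC^n$ writes $\triangle_\CC\psi_Y$ as a sum of terms that are at least quadratic in $\ddb\psi_Y$. So $\psi_Y$ is polyhomogeneous by bootstrapping.

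\begin{lemma} \label{lem2}
\begin{enumerate}
\item Let $\phi$ be polyhomogeneous on $X_{reg}$ of order $\ge m$, where $m\le-2$. Given $c$ and $l$, there are polyhomogeneous functions $\phi_j$ of order $\ge m+2$ so that on $X_{reg}$,
\[
(t\partial_t-\triangle_{KE})\sum_{j=0}^{l+1}t^{-c}(\log t)^j\phi_j=t^{-c}(\log t)^l\phi.
\]
\item Let $\psi$ be polyhomogeneous on $Y$ of growth $\le m$, where $m\ge-2n$. Then $\psi=\triangle_Y\psi'$ for a polyhomogeneous $\psi'$ of growth $\le m+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the operator $c+\triangle_{KE}$ agrees with $\triangle_\CC$ to leading order at $x$. By the first fact above and Borel's lemma, it can be inverted to infinite order at $x$, with a gain of two orders. Descending through the powers of $\log t$, we reduce to a right-hand side $\sum_{j\le l}t^{-c}(\log t)^j\phi_j'$ in which each $\phi_j'$ vanishes to infinite order at $x$. We solve for its component in $\ker(c+\triangle_{KE})$ by integrating in $\log t$. We solve for the orthogonal component by inverting $c+\triangle_{KE}$, again descending through the powers of $\log t$. These last two steps produce smooth orbifold functions, which have order $\ge0\ge m+2$.

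For (2), first solve the equation to infinite order at infinity. The remainder decays rapidly, so it is the Laplacian of a function that is $O(|w|^{2-2n})$ \cite[Section 4]{Joyce}. This function is polyhomogeneous by bootstrapping, and $2-2n\le m+2$.
\end{proof}

\section{Model flow} \label{sect3}

In this section we define $\omega_{mod}$, introduce the function spaces in which we will correct it, and estimate its error $f$.

Put $\rho=(1+t|z|^2)^{1/2}$. We regard a function $\psi$ on $Y$ as the time-dependent function $\psi(w)=\psi\circ\delta_t$ on $U$. Put $\sigma_1=1-\chi(|w|/R_0)$, extended by one to $M$. For large $t$, the {\em inner region} $\{|z|\le r_0\}$ and the {\em outer region} $\{|w|\ge2R_0\}$ cover $M$. Define
\begin{equation} \label{3.1}
\omega_{mod}=
\begin{cases}
\delta_t^*\omega_Y+\ddb q_{in}&\text{in the inner region,}\\
t\omega_{KE}+\beta+\ddb q_{out}&\text{in the outer region,}
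\end{cases}
\end{equation}
where
\[
q_{in}=\sigma_1\cdot\left(t(\phi_{KE}-|z|^2)+\phi_\beta\right),\qquad q_{out}=\sigma_0\,\psi_Y(w).
\]
On the overlap, both expressions equal $\ddb(t\phi_{KE}+\phi_\beta+\psi_Y(w))$.

For a weight $W$, we write $F=\OO(W)$ if $\rho^k|\nabla^k(t\partial_t)^jF|\le C_{jk}W$ for all $j$ and $k$, when $t$ is large. Here one can use $\delta_t^*g_Y$ in the inner region and $tg_{KE}$ in the outer region or, by Lemma \ref{lem3} below, $g_{mod}$ everywhere. The notation $\OO(t^{-\infty})$ means $\OO(t^{-N})$ for every $N$.

We compactify $M\times[T,\infty)$ to a manifold with corners, by adding two faces at $t=\infty$. Near the interior $X_{reg}$ of the {\em outer face}, the coordinates are the point of $X_{reg}$ and $t^{-1/2}$. Near the interior $Y$ of the {\em inner face}, they are the image of the point under $\delta_t$, and $t^{-1/2}$. Near the corner, they are $|z|$, $|w|^{-1}$ and the point of the link. Time derivatives are always taken at a fixed point of $M$, so $t\partial_t$ reads as $t\partial_t+V$ in the inner coordinates. Components of tensors are taken in orthonormal frames for $\delta_t^*g_Y$ or $tg_{KE}$.

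A function or tensor on this space is {\em polyhomogeneous} if it has joint asymptotic expansions at the faces, in real powers of the boundary defining functions and nonnegative integer powers of their logarithms, that can be differentiated termwise. Such an $F$ has an {\em inner expansion} $\sum t^{-c}(\log t)^l\psi_{c,l}$ with polyhomogeneous coefficients on $Y$, and an {\em outer expansion} $\sum t^{-c}(\log t)^l\phi_{c,l}$ with polyhomogeneous coefficients on $X_{reg}$.

\begin{definition} \label{defn1}
The space $\PP^{a,b}$ consists of the polyhomogeneous $F$ for which $c\ge a$ throughout the inner expansion and $c\ge b$ throughout the outer expansion. An inner term is a function $t^{-c}(\log t)^l\sigma_0\psi(w)$, and an outer term is a function $t^{-c}(\log t)^l\sigma_1\phi$, where $\psi$ and $\phi$ are polyhomogeneous on $Y$ and $X_{reg}$, respectively.
\end{definition}

We use the following standard properties; see \cite[Section 2A]{Mazzeo} and \cite{Melrose}. They reflect the identity $t^{-1/2}=|z|/|w|$.
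\begin{itemize}
\item[(P1)] Elements of $\PP^{a,b}$ are $\OO(t^{-a+\epsilon}\rho^{2a-2b})$ for all $\epsilon>0$. Indices add under products. The operator $\ddb$ maps $\PP^{a,b}$ to $\PP^{a,b+1}$, and $\partial_t$ maps it to $\PP^{a+1,b+1}$. A smooth function of polyhomogeneous quantities that are continuous up to the faces is polyhomogeneous.
\item[(P2)] If $F\in\PP^{a,b}$ then $\psi_{c,l}$ has growth $\le2(c-b)$ and $\phi_{c,l}$ has order $\ge2(a-c)$. Inner and outer terms whose coefficients obey these bounds lie in $\PP^{c,b}$ and $\PP^{a,c}$, respectively. Subtracting from $F$ its inner terms with $c<a'$ leaves an element of $\PP^{a',b}$, and subtracting its outer terms with $c<b'$ leaves an element of $\PP^{a,b'}$.
\item[(P3)] If $F_j\in\PP^{\gamma_j,\gamma_j}$ and $\gamma_j\uparrow\infty$ then there is an $F$ with $F-\sum_{j<k}F_j\in\PP^{\gamma_k,\gamma_k}$ for all $k$.
\end{itemize}
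By (P2), $F$ is a finite sum of inner and outer terms modulo $\PP^{N,N}$, for any $N$. We also note that
\begin{itemize}
\item[(P4)] If all outer exponents of a polyhomogeneous $F$ exceed $\gamma$, and $F=O(t^{-\gamma})$ on regions where $\rho$ is bounded, then $F=\OO(t^{-\gamma})$.
\end{itemize}
Indeed, the inner expansion begins with $t^{-\gamma}\psi$, where $\psi$ decays at infinity. After subtracting this inner term, both indices exceed $\gamma$ and (P1) applies.

\begin{lemma} \label{lem3}
For large $t$, the form $\omega_{mod}$ is K\"ahler and polyhomogeneous, and lies in the class $\alpha-2\pi t\,c_1(M)$. Equation (\ref{2.1}) holds with a polyhomogeneous $f$, and
\begin{align}
\omega_{mod}-\delta_t^*\omega_Y&=\OO(\rho^2/t),&f&=\OO(\rho^2/t)&&\text{in the inner region,}\label{3.2}\\
\omega_{mod}-t\omega_{KE}&=\OO(\rho^{-2}),&f&=\OO(\rho^{-4})&&\text{in the outer region.}\label{3.3}
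\end{align}
In particular, $f\in\PP^{1,2}$ and $f=\OO(t^{-1})$.
\end{lemma}
\begin{proof}
We have $q_{in}=\OO(\rho^4/t)$, $q_{out}=\OO(\rho^{2-2n})$, $\beta=\OO(t^{-1})$ and $\rho^2\le\const t$. This gives the estimates for $\omega_{mod}$. Positivity follows from (\ref{3.2}) where $\rho\le t^{1/4}$ and from (\ref{3.3}) elsewhere. The class of $\omega_{mod}$ is as claimed on each of the two regions. Their overlap has $b_1=0$, so the Mayer-Vietoris sequence shows that it is as claimed on $M$.

Since $\Ric(\omega_Y)=0$ and $\Ric(\omega_{KE})=-\omega_{KE}$, equation (\ref{2.1}) holds in the respective regions with
\begin{equation} \label{3.4}
f=\frac{s_\beta+h(w)}t+\partial_tq_{in}-\log\frac{\omega_{mod}^n}{\delta_t^*\omega_Y^n},
\qquad
f=\frac{s_\beta}t+\partial_tq_{out}-\log\frac{\omega_{mod}^n}{t^n\omega_{KE}^n}.
\end{equation}
By (\ref{2.4}) and Lemma \ref{lem1}, on the overlap both expressions equal
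\[
t^{-1}(s_\beta+V\psi_Y)+\phi_{KE}-\log\left(\omega_{mod}^n/t^n\omega_\CC^n\right).
\]
Each term in the first expression is $\OO(\rho^2/t)$. In the second one, the logarithm is $t^{-1}s_\beta+\OO(\rho^{-4})$ and $\partial_tq_{out}=\OO(\rho^{-4})$. Polyhomogeneity follows from the formulas and (P1), and the last statement follows from (P4).
\end{proof}

\section{Approximate K\"ahler-Ricci flows} \label{sect4}

In this section we correct the model so that the error vanishes to infinite order. There is one free eigenfunction of $\triangle_{KE}$ for each positive eigenvalue. Put
\[
\eta=\min\left(\lambda_1,\tfrac14\right),\qquad L_0=\partial_t-\triangle_{\omega_{mod}}.
\]
By (P1), $L_0$ maps $\PP^{a,b}$ to $\PP^{a,b+1}$. By Lemma \ref{lem3}, it equals $\partial_t-t^{-1}\triangle_{KE}+O(t^{-2})$ on compact subsets of $X_{reg}$, and $-\triangle_Y+O(t^{-\eta})$ on compact subsets of $Y$, when acting on polyhomogeneous functions.

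\begin{lemma} \label{lem4}
Given $F\in\PP^{\gamma,\gamma+1}$, there is a $v\in\PP^{\gamma,\gamma}$ with $L_0v-F\in\PP^{\gamma+\eta,\gamma+\eta+1}$. If $F\in\PP^{\gamma,\gamma+\eta+1}$ then we can take $v\in\PP^{\gamma,\gamma+\eta}$.
\end{lemma}
\begin{proof}
Consider a term $t^{-c-1}(\log t)^l\phi$ in the outer expansion of $F$, with $\gamma\le c<\gamma+\eta$. Then $\phi$ has order $\ge2(\gamma-c)-2$. By Lemma \ref{lem2}(1), the term is the image under $\partial_t-t^{-1}\triangle_{KE}$ of a sum $\sum_jt^{-c}(\log t)^j\phi_j$, with $\phi_j$ of order $\ge2(\gamma-c)$. Multiply these sums by $\sigma_1$ and add them, to obtain $v'\in\PP^{\gamma,\gamma}$. Then $F'=F-L_0v'$ lies in $\PP^{\gamma,\gamma+\eta+1}$. If $F$ was already in this space then $v'=0$.

Now consider a term $t^{-c}(\log t)^l\psi$ in the inner expansion of $F'$, with $\gamma\le c<\gamma+\eta$. Then $\psi$ has growth $\le2(c-\gamma-\eta)-2$, a number that exceeds $-2n$. By Lemma \ref{lem2}(2), $\psi=-\triangle_Y\psi'$ with $\psi'$ of growth $\le2(c-\gamma-\eta)$. The sum $v''$ of the inner terms $t^{-c}(\log t)^l\sigma_0\psi'$ lies in $\PP^{\gamma,\gamma+\eta}$, and $F'-L_0v''\in\PP^{\gamma+\eta,\gamma+\eta+1}$. Take $v=v'+v''$.
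\end{proof}

If $u\in\PP^{\eta,\eta}$ then $\ddb u\in\PP^{\eta,\eta+1}$, so $\omega_{mod}+\ddb u$ is K\"ahler for large $t$. We call such a $u$ a {\em formal solution} if $\EE(u)=\OO(t^{-\infty})$. Below, $\phi_\lambda$ denotes a function on $X$, possibly zero, with $-\triangle_{KE}\phi_\lambda=\lambda\phi_\lambda$.

\begin{proposition} \label{prop1}
\begin{enumerate}
\item There is a formal solution $u_*$.
\item Let $u$ be a formal solution and let $\Phi=\sum_{\gamma\le\lambda<\gamma+\eta}t^{-\lambda}\phi_\lambda$, where $\gamma\ge\eta$. There is a formal solution $u'$ with $u'-u-\sigma_1\Phi\in\PP^{\gamma,\gamma+\eta}$.
\item Let $\omega=\omega_{mod}+\ddb u$ with $u\in\PP^{\eta,\eta}$. Given $\phi_{\lambda_1}$, there is a $v_*$ with $(\partial_t-\triangle_\omega)v_*=\OO(t^{-\infty})$ and $v_*-t^{-\lambda_1}\sigma_1\phi_{\lambda_1}\in\PP^{\lambda_1,\lambda_1+\eta}$.
\end{enumerate}
\end{proposition}
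\begin{proof}
If $u\in\PP^{\eta,\eta}$ and $v\in\PP^{\gamma,\gamma}$, with $\gamma\ge\eta$, then (\ref{2.3}) and (P1) give
\begin{equation} \label{4.1}
\EE(u+v)-\EE(u)-L_0v\in\PP^{\gamma+\eta,\gamma+\eta+2}.
\end{equation}
So if $\EE(u)\in\PP^{\gamma,\gamma+1}$ then Lemma \ref{lem4} gives a $v\in\PP^{\gamma,\gamma}$ with $\EE(u+v)\in\PP^{\gamma+\eta,\gamma+\eta+1}$. Iterating, and summing the corrections by (P3), we obtain a formal solution.

For (1), start from $u=0$, for which $\EE(0)=f\in\PP^{\eta,\eta+1}$. For (2), start from $u+\sigma_1\Phi$. We have $\sigma_1\Phi\in\PP^{\gamma,\gamma}$. Since $(\partial_t-t^{-1}\triangle_{KE})\Phi=0$, we also have $L_0(\sigma_1\Phi)\in\PP^{\gamma,\gamma+2}$. Hence $\EE(u+\sigma_1\Phi)\in\PP^{\gamma,\gamma+\eta+1}$. The first correction then lies in $\PP^{\gamma,\gamma+\eta}$, as do all of the later ones. For (3), note that (\ref{4.1}) also holds with the operator $\partial_t-\triangle_\omega$ in place of $\EE$. The argument for (2) applies, starting from $t^{-\lambda_1}\sigma_1\phi_{\lambda_1}$.
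\end{proof}

\section{Flows with arbitrary initial metric} \label{sect5}

In this section we show, without a rate, that every flow starting in $\alpha$ approaches $\omega_*=\omega_{mod}+\ddb u_*$. No smallness is assumed.

We first describe the local geometry of the model. There is a $c_0>0$ with the following property. Given $m\in M$ and large $t$, put $\rho=\rho(m,t)$. Then there is a holomorphic chart around $m$, onto the unit ball, in which the metrics $\rho^{-2}g_{mod}(t+\rho^2s)$, $s\in[-c_0,0]$, are uniformly equivalent to the Euclidean metric and have uniformly bounded space and time derivatives of each order. Where $\rho$ is bounded, pull back a chart on $Y$ by $\delta_t$ and use (\ref{3.2}). Elsewhere, take a ball in $X_{reg}$ whose radius is a small multiple of $\rho/\sqrt t$ and use (\ref{3.3}). We call these spacetime regions {\em standard cylinders}, and shrink them by a definite factor when applying interior estimates. The same statements hold for $g_*$. In particular, the curvature of $g_*$ and $\partial_tg_*$ are bounded.

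\begin{proposition} \label{prop2}
Let $\omega=\omega_{mod}+\ddb u$, with $\EE(u)=0$, be a K\"ahler-Ricci flow that starts in $\alpha$. Then $u$ is bounded. The metric $g$ is uniformly equivalent to $g_{mod}$, with bounded derivatives of each order in the standard cylinders. Moreover,
\begin{equation} \label{5.1}
|\omega-\omega_{mod}|\le\const\rho^{-2},\qquad\lim_{t\to\infty}\max_M|\omega-\omega_{mod}|=0.
\end{equation}
If $u(T)$ is normalized to have mean zero then these statements are uniform as $g(0)$ ranges over a set that is compact in the smooth topology.
\end{proposition}
\begin{proof}
Put $v=u-u_*$, $f_*=\EE(u_*)$, $D=\log(\omega^n/\omega_*^n)$ and $S=\tr_\omega\omega_*$. Then $\partial_tv=D-f_*$. The maximum principle gives
\[
\max_M|v(t)|\le\max_M|v(T)|+\int_T^\infty\max_M|f_*(s)|\,ds<\infty.
\]
Put $\Box=\partial_t-\triangle_\omega$. We have
\begin{align*}
\Box v&=D-f_*-n+S,\\
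\Box D&=-\tr_{\omega_*}\partial_t\omega_*-\tr_\omega\Ric(\omega_*)\le C(1+S),\\
\Box\log S&\le C(1+S).
\end{align*}
The last line is the parabolic Schwarz lemma \cite[Section 4]{SongTian}, with an extra bounded term $S^{-1}\tr_\omega\partial_t\omega_*$. The constant $C$ depends only on the bounds for the curvature and the time derivative of $g_*$. With $\Lambda=C+1$, both $\Box(D-\Lambda v)$ and $\Box(\log S-\Lambda v)$ are at most $C'-\Lambda D-S$. Consider maxima over $M\times[T,t]$ that occur after time $T$. At such a maximum of $D-\Lambda v$ we have $\Lambda D\le C'$. Since $-D\le n\log S$, at such a maximum of $\log S-\Lambda v$ we have $S\le C'+\Lambda n\log S$. As $v$ is bounded, it follows that $D$ and $S$ are bounded above. Hence $\omega$ and $\omega_*$ are uniformly equivalent.

A K\"ahler-Ricci flow on a parabolic cylinder that is uniformly equivalent to the Euclidean metric has interior bounds on all of its derivatives \cite{ShermanWeinkove}. We apply this in the standard cylinders. By (\ref{2.3}), $v$ then solves a linear equation with uniformly smooth coefficients there, with right-hand side $-f_*$. Schauder estimates give $\rho^k|\nabla^kv|\le C_k$. This proves the first part of (\ref{5.1}).

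Suppose that the second part fails at points $(m_i,t_i)$ with $t_i\to\infty$. By the first part, $\rho(m_i,t_i)$ is bounded. Transfer $v(t_i+s)$ to $Y$ by $\delta_{t_i}$. The transferred forms $\omega_*(t_i+s)$ converge to $\omega_Y$, smoothly on compact subsets of $Y\times\R$. After passing to a subsequence, we obtain a bounded smooth limit $v_\infty$ on $Y\times\R$ with $\ddb v_\infty\not\equiv0$. The flow $\omega_\infty=\omega_Y+\ddb v_\infty$ is uniformly equivalent to $\omega_Y$, and
\[
\partial_sv_\infty=\log\frac{\omega_\infty^n}{\omega_Y^n},\qquad\partial_s^2v_\infty=-R(\omega_\infty).
\]
Every K\"ahler-Ricci flow on $M\times[0,\infty)$ has $R\ge-n/t$, so $R(\omega_\infty)\ge0$. Thus for each $y\in Y$, the function $v_\infty(y,\cdot)$ is bounded and concave on $\R$, and so is constant. Hence $\omega_\infty^n=\omega_Y^n$.

It follows that $v'=v_\infty-\inf v_\infty$ solves a uniformly elliptic equation $A^{i\overline j}\partial_i\overline\partial_jv'=0$ on $Y$, whose coefficients satisfy scale invariant bounds. The Harnack inequality holds on the connected hypersurfaces $\{|w|=r\}$, with a constant that is independent of $r\ge1$. By the maximum principle,
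\[
\sup_{|w|\le r}v'\le\const\inf_{|w|\le r}v'.
\]
The right-hand side tends to zero as $r\to\infty$. So $v_\infty$ is constant, which is a contradiction.

The bounds depend on the flow only through its value at time $T$. In the contradiction argument, the points $(m_i,t_i)$ may belong to different flows. This gives the uniformity.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}} \label{sect6}

In this section we first improve Proposition \ref{prop2} to a complete expansion. A barrier carries decay from the outer region into the ALE region, and the heat equation on $X$ then improves the decay in the outer region. Afterward we read off the rate in Theorem \ref{thm1} from the expansion.

\begin{definition} \label{defn2}
An operator $L=\partial_t-A^{i\overline j}\partial_i\overline\partial_j$ on $M\times[T,\infty)$ is admissible if $A$ is uniformly equivalent to $g_{mod}^{-1}$, has bounded derivatives of each order in the standard cylinders, and satisfies $|A-g_{mod}^{-1}|\le\const\rho^{-2}$ and $\lim_{t\to\infty}\max_M|A-g_{mod}^{-1}|=0$.
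\end{definition}

By Proposition \ref{prop2}, the operator in (\ref{2.3}) is admissible whenever each of $u$ and $u'$ either lies in $\PP^{\eta,\eta}$ or is the potential of a flow starting in $\alpha$.

\begin{lemma} \label{lem5}
Let $L$ be admissible and let $v$ be a bounded function with $Lv=\OO(t^{-\infty})$. Suppose that $v=O(t^{-\gamma})$ on compact subsets of $X_{reg}$, where $\gamma\ge0$. Then for large $t$,
\begin{equation} \label{6.1}
\rho^k|\nabla^kv|\le C_k\,t^{\frac14-\gamma}\rho^{-\frac12}
\end{equation}
on $M$. Also, there are eigenfunctions $\phi_\lambda$ so that on compact subsets of $X_{reg}$,
\begin{equation} \label{6.2}
v=\sum_{\gamma\le\lambda<\gamma+\eta}t^{-\lambda}\phi_\lambda+O(t^{-\gamma-\eta}).
\end{equation}
The constants and the sizes of the $\phi_\lambda$ are controlled by $\gamma$, $T$ and the bounds in the hypotheses.
\end{lemma}
\begin{proof}
Let $\zeta$ be a smooth positive function on $Y$ that equals $|w|^{-5/2}$ near infinity. By Lemma \ref{lem2}(2), $\zeta=-\triangle_Y\Psi$ with $\Psi$ of growth $\le-\frac12$. Since $2-2n<-\frac12<0$, the leading term of $\Psi$ is a positive multiple of $|w|^{-1/2}$. By the maximum principle, $\Psi>0$. Thus $\Psi(w)$ is comparable to $\rho^{-1/2}$.

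Put $B=t^{\frac14-\gamma}\Psi(w)$. In the inner region, $|\partial_tB|\le\const(\rho^2/t)\rho^{-2}B$, and
\[
LB\ge t^{\frac14-\gamma}\left(\zeta-\const\left(|A-\delta_t^*g_Y^{-1}|+\rho^2/t\right)\rho^{-\frac52}\right).
\]
Note that $\rho^2/t=t^{-1}+|z|^2$. By (\ref{3.2}) and admissibility, there are $r_1,c>0$ and $T_1$ so that $LB\ge c\,t^{\frac14-\gamma}\rho^{-\frac52}$ on $\{|z|\le r_1\}\times[T_1,\infty)$. For large $\Lambda$, we have $\Lambda LB\ge|Lv|$ in this region and $\Lambda B\ge|v|$ on its parabolic boundary. Hence $|v|\le\Lambda B$ there. This gives (\ref{6.1}) for $k=0$. Schauder estimates in the standard cylinders give it for all $k$, along with the corresponding bounds for time derivatives.

Regard $\widetilde v=\sigma_1v$ as a function on $X$ and put $H=(t\partial_t-\triangle_{KE})\widetilde v$. In the outer region,
\[
H=tLv+t\left(A-(tg_{KE})^{-1}\right)^{i\overline j}\partial_i\overline\partial_jv.
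\]
By (\ref{3.3}), admissibility and (\ref{6.1}),
\begin{equation} \label{6.3}
|H|\le\const t^{\frac54-\gamma}\rho^{-\frac92}\le\const t^{\frac54-\gamma}\rho^{-\frac72}\le\const t^{-\gamma-\frac12}|z|^{-\frac72}.
\end{equation}
This also holds where $R_0\le|w|\le2R_0$, since $\rho$ is bounded there. As $2n\ge4$, we obtain $\|H\|_{L^1(X)}=O(t^{-\gamma-\frac12})$. Also, $\|\widetilde v\|_{L^1(X)}=O(t^{-\gamma})$ by (\ref{6.1}).

Let $e$ be an eigenfunction with eigenvalue $\lambda<\gamma+\frac12$ and put $y=\int_X\widetilde ve\,\omega_{KE}^n$. Since $e$ is bounded, $t\partial_t(t^\lambda y)=O(t^{\lambda-\gamma-\frac12})$. So $y=y_0t^{-\lambda}+O(t^{-\gamma-\frac12})$ for some constant $y_0$, which vanishes if $\lambda<\gamma$. The semigroup $e^{\tau\triangle_{KE}}$ is a contraction on $L^1$, and maps $L^1$ to $L^2$ when $\tau=1$. Hence on the complement of these eigenfunctions, its $L^1$ operator norm is $O(e^{-(\gamma+\frac12)\tau})$. By Duhamel's formula in $\tau=\log t$, the remaining component of $\widetilde v$ is $O(t^{-\gamma-\frac12}\log t)$ in $L^1$. This proves (\ref{6.2}) in $L^1$. Interior estimates for the heat equation, with (\ref{6.3}), give it uniformly on compact subsets of $X_{reg}$.
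\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $u$ be the potential of the flow. Apply Lemma \ref{lem5} to $u-u_*$ with $\gamma=0$. The only eigenvalue in $[0,\eta)$ is zero. After subtracting a constant from $u$, we have $u-u_*=O(t^{-\eta})$ on compact subsets of $X_{reg}$.

Put $\gamma_j=\eta+j\eta/2$ and $u_0=u_*$. Suppose that $u_j$ is a formal solution with $u-u_j=O(t^{-\gamma_j})$ on compact subsets of $X_{reg}$. Lemma \ref{lem5} gives a sum $\Phi$ of modes so that $u-u_j-\Phi=O(t^{-\gamma_j-\eta})$ on such sets. Proposition \ref{prop1}(2) then gives a formal solution $u_{j+1}$ with $u_{j+1}-u_j\in\PP^{\gamma_j,\gamma_j}$ and $u-u_{j+1}=O(t^{-\gamma_{j+1}})$ on such sets.

By (P3), there is a $u_\infty\in\PP^{\eta,\eta}$ with $u_\infty-u_j\in\PP^{\gamma_j,\gamma_j}$ for all $j$. Applying (\ref{6.1}) and its analog for time derivatives to $u-u_j$, with $j$ arbitrarily large, shows that $u-u_\infty=\OO(t^{-\infty})$. Therefore
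\begin{equation} \label{6.4}
u\in\PP^{\eta,\eta}.
\end{equation}
We take $u^{(N)}$ to be a finite sum of inner and outer terms that agrees with $u$ modulo $\PP^{N+1,N+1}$.
\end{proof}

The next lemma converts decay in the outer region into a uniform estimate for the metric, with no loss. It uses the theorem of Conlon and Hein \cite[Section 3]{ConlonHein} that on an asymptotically conical K\"ahler manifold with $\Ric\ge0$, a harmonic function of growth rate less than two is pluriharmonic.

\begin{lemma} \label{lem6}
Let $L$ be the operator in (\ref{2.3}), with $u,u'\in\PP^{\eta,\eta}$. Let $v$ be polyhomogeneous, with all outer exponents greater than $\gamma-1$. If $Lv=O(t^{-\gamma})$ on regions where $\rho$ is bounded then $\ddb v=\OO(t^{-\gamma})$.
\end{lemma}
\begin{proof}
Let $t^{-c}(\log t)^l\psi$ be the largest term in the inner expansion of $v$ whose coefficient is not pluriharmonic. By (P4), it is enough to show that this term, if it exists, is $O(t^{-\gamma})$. Suppose that it is not. Then $c\le\gamma$, so $\psi$ has growth rate less than two by (P2).

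The coefficient of $t^{-c}(\log t)^l$ in the inner expansion of $Lv$ must vanish. It equals $p-\triangle_Y\psi$, where $p$ comes from applying $\partial_t$ to larger terms of $v$. Since $V$ is holomorphic, $p$ is pluriharmonic. As $p=\triangle_Y\psi$ tends to zero at infinity, $p=0$. Thus $\psi$ is harmonic and hence pluriharmonic, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Taking $u'=0$ in (\ref{2.3}) gives $Lu=-f=\OO(t^{-1})$. By (\ref{6.4}), Lemma \ref{lem6} applies with $\gamma=1$. Hence $\omega-\omega_{mod}=\OO(t^{-1})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{thm1} and (\ref{3.2}), $\omega-\delta_t^*\omega_Y=\OO(\rho^2/t)$ in the inner region. So $(\delta_s^{-1})^*g(s+\cdot)$ converges to $g_Y$ on compact subsets of $Y\times\R$. Also, the curvature norms of $g$ and $\delta_t^*g_Y$ differ by $O(t^{-1})$ in the inner region, and $|\Rm(g)|=O(t^{-1})$ outside of it. Since $\omega=\OO(1)$, we have $\Ric=-\partial_t\omega=\OO(t^{-1})$.

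Finally, $\log(\omega^n/t^n\omega_{KE}^n)=\OO(t^{-1})$ in the outer region, by (\ref{3.4}) and Theorem \ref{thm1}. Where $|w|\le3R_0$, we have $\log(\omega^n/\delta_t^*\omega_Y^n)=\OO(t^{-1})$, and $\delta_t^*\omega_Y^n=t^n\omega_Y^n$. In both regions, $R=-\partial_t\log\omega^n=-n/t+O(t^{-2})$.
\end{proof}

\section{Proof of Theorem \ref{thm3}} \label{sect7}

In this section we show that the first nonconstant mode on $X$ controls the difference of two flows, and that this mode really occurs.

Let $L$ be admissible and let $v$ be bounded, with $Lv=\OO(t^{-\infty})$. Apply Lemma \ref{lem5} with $\gamma=0$ and subtract the resulting constant. Finitely many further applications raise $\gamma$ to $\lambda_1$, and one more gives
\begin{equation} \label{7.1}
v=c+t^{-\lambda_1}\phi+O(t^{-\lambda_1-\kappa})
\end{equation}
on compact subsets of $X_{reg}$. Here $c$ is a constant, $-\triangle_{KE}\phi=\lambda_1\phi$, and $\kappa\in(0,\eta)$ depends only on $X$. The sizes of $c$, $\phi$ and the error are controlled by $T$ and the bounds for $L$, $Lv$ and $|v|$. We write $\phi=\ell(v)$.

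\begin{proof}[Proof of part (1)]
Put $v=u-u_*$. It lies in $\PP^{\eta,\eta}$ by (\ref{6.4}), so (\ref{7.1}) holds with $c=0$. Let $p$ be the constant $\phi(x)$. By $\Gamma$-invariance, $\phi-p=O(|z|^2)$. Put
\begin{equation} \label{7.2}
\widetilde v=t^{-\lambda_1}\left(\sigma_0p+\sigma_1(\phi-\sigma_0p)\right).
\end{equation}
Then $\ddb\widetilde v$ and $\partial_t\widetilde v$ are $\OO(t^{-1-\lambda_1})$, and the outer exponents of $v-\widetilde v$ exceed $\lambda_1$. Lemma \ref{lem6}, applied to $v-\widetilde v$ with $\gamma=1+\lambda_1$, gives $\omega-\omega_*=\OO(t^{-1-\lambda_1})$. The formal solution $u_*$ was constructed without reference to $g(0)$. We take $u^\alpha$ to be a finite sum of inner and outer terms that agrees with $u_*$ modulo $\PP^{N,N}$, where $N>1+\lambda_1$.
\end{proof}

\begin{proof}[Proof of part (2)]
Let $L=\partial_t-\triangle_{\omega(t)}$, which is admissible. Fix a compact subset of $X_{reg}$ on which the constants and the $\lambda_1$-eigenfunctions remain linearly independent. Expansions will be compared on this set.

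We first find a solution of $Lv=0$, defined for large $t$, with $\ell(v)\neq0$. Let $v_*$ be given by Proposition \ref{prop1}(3), for some $\phi_{\lambda_1}\neq0$. For $s>T$, let $v_s$ solve
\[
Lv_s=\chi(t/s)\,Lv_*,\qquad v_s(T)=v_*(T).
\]
The right-hand side is $\OO(t^{-\infty})$ uniformly in $s$. So the functions $v_s$ are uniformly bounded, and (\ref{7.1}) holds for them uniformly in $s$. Since $v_s=v_*$ at time $s$, comparing the expansions at that time gives $\ell(v_s)=\phi_{\lambda_1}+O(s^{-\kappa})$. Fix $s$ so large that $\ell(v_s)\neq0$. Note that $Lv_s=0$ for $t\ge2s$.

Next we move the initial time to zero. For solutions of $Lv=0$ on $[2s,\infty)$, the linear map $\ell$ is continuous in $v(2s)\in L^2(M)$, by smoothing and the control in (\ref{7.1}). The values at time $2s$ of the smooth solutions on $[0,\infty)$ are dense in $L^2(M)$. Indeed, a function orthogonal to all of them is the terminal value of a solution to the conjugate heat equation that vanishes at time zero. It is therefore zero, by backward uniqueness \cite{LM}. Hence there is a smooth solution $v$ of $Lv=0$ on $M\times[0,\infty)$ with $\ell(v)\neq0$.

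For small $\epsilon>0$, let $\omega_\epsilon(t)$ be the flow starting from $\omega(0)+\epsilon\ddb v(0)$. Then $\omega_\epsilon=\omega+\epsilon\ddb v_\epsilon$, where
\[
\partial_tv_\epsilon=\epsilon^{-1}\log(\omega_\epsilon^n/\omega^n),\qquad v_\epsilon(0)=v(0).
\]
We have $|v_\epsilon|\le\max|v(0)|$, and $v_\epsilon\to v$ on bounded time intervals as $\epsilon\to0$. By (\ref{2.3}) and Proposition \ref{prop2}, the functions $v_\epsilon$ are annihilated by operators that are admissible uniformly in $\epsilon$. So (\ref{7.1}) holds for them uniformly. Comparing the expansions at a fixed large time $t$ gives $\limsup_{\epsilon\to0}|\ell(v_\epsilon)-\ell(v)|\le\const t^{-\kappa}$. Thus $\ell(v_\epsilon)\neq0$ for all small $\epsilon$.

By (\ref{6.4}), $v_\epsilon$ is polyhomogeneous, so its expansion can be differentiated. On compact subsets of $X_{reg}$,
\[
\omega_\epsilon-\omega=\epsilon t^{-\lambda_1}\ddb\,\ell(v_\epsilon)+o(t^{-\lambda_1})
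\]
with respect to $g_{KE}$. The form $\ddb\,\ell(v_\epsilon)$ has nonzero trace, and $g(t)$ is asymptotic to $tg_{KE}$ on these sets. This proves part (2).
\end{proof}

\section{Proof of Theorem \ref{thm4}} \label{sect8}

The preceding sections were written for any dimension, so they prove Theorem \ref{thm4} for quotient singularities. In this section we treat a general cone $\CC$, in which case $n\ge3$. We write $|z|$ for its radius, normalized so that $\omega_\CC=\ddb|z|^2$. The link is connected and has $b_1=0$. The construction of $Y$ and $\delta_t$, and the two facts about monomials, are unchanged. We take $\nu<1$, and decrease it when necessary. There are four things to check.

\subsection{Analysis on $X$}
Let $\phi_{KE}$ be a bounded local potential for $\omega_{KE}$. As $\triangle_\CC(\phi_{KE}-|z|^2)=O(|z|^\nu)$, the function $\phi_{KE}-|z|^2$ is a finite sum of homogeneous harmonic functions of degree at most two, plus $O(|z|^{2+\nu})$. These harmonic functions are pluriharmonic, because $\omega_{KE}-\omega_\CC=O(|z|^\nu)$. After subtracting them, (\ref{2.4}) is replaced by
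\begin{equation} \label{8.1}
\phi_{KE}=|z|^2+O(|z|^{2+\nu}),\qquad\omega_{KE}^n=e^{\phi_{KE}+P}\omega_\CC^n.
\end{equation}
Here $P=O(|z|^\nu)$ is the real part of a holomorphic function. Expanding that function into homogeneous ones shows that $P$ is polyhomogeneous, both on $X_{reg}$ and in the sense of Section \ref{sect3}. Bootstrapping (\ref{8.1}) shows that $\phi_{KE}$ is polyhomogeneous; compare \cite{Benabida}.

We use the Friedrichs extension of $\triangle_{KE}$, and this defines $\lambda_1$. Since $X$ is locally biLipschitz to a cone, the Sobolev inequality holds. Hence the spectrum is discrete, and the heat semigroup is a contraction on $L^1$ that maps $L^1$ to $L^\infty$. Eigenfunctions are bounded, as are solutions in the domain of $\triangle_{KE}$ to $(c+\triangle_{KE})\phi'=\phi$ when $\phi$ is bounded and polyhomogeneous. By bootstrapping, they are polyhomogeneous of order $\ge0$. These are the properties of $X$ that were used in Lemmas \ref{lem2}(1) and \ref{lem5}.

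\subsection{The two pieces}
The restriction of $\alpha$ to the link need not vanish. It is represented by a primitive basic harmonic $(1,1)$-form, whose pullback $\xi$ to the cone is closed, traceless and invariant under dilations \cite[Section 4]{ConlonHein}. The singularity is rational, hence Cohen-Macaulay, and $n\ge3$. So $\HH^1({\mathcal O})$ vanishes on the punctured ball, and $\omega_0=\xi+\ddb\psi_0$ there.

Define $\beta_0$ and $\theta$ as in the proof of Lemma \ref{lem1}. Now $\beta_0=\xi$ near $x$, and $\theta$ extends to $Y$ by $\xi$. The trace of $\beta_0$ is polyhomogeneous and $O(|z|^{\nu-2})$. Solving the Poisson equation first to infinite order at $x$, and then globally, gives a form $\beta$ of constant trace with
\[
\beta=\xi+\ddb\phi_\beta\quad\text{for }|z|\le r_0,\qquad\phi_\beta=O(|z|^\nu).
\]
As before, $\theta+\Lambda\ddb\Theta(|w|^2)$ is K\"ahler for large $\Lambda$. Goto \cite{Goto}, see also \cite[Theorem 4.3]{ConlonHein}, constructed a Ricci flat metric in each K\"ahler class on $Y$, which near infinity has the form
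\[
\omega_Y=\xi+\ddb(|w|^2+\psi_Y),\qquad\psi_Y=O(|w|^{-\nu}).
\]
The proofs that $\omega_Y^n=\omega_\CC^n$, that $\psi_Y$ is polyhomogeneous and that $h$ exists are unchanged, as ${\mathcal L}_V\xi=0$. For Lemma \ref{lem2}(2), a rapidly decaying function on $Y$ is the Laplacian of a decaying one \cite[Section 2.2]{ConlonHein}. By bootstrapping, the latter has growth $\le2-2n$.

\subsection{The model}
We again define $\omega_{mod}$ by (\ref{3.1}). The two expressions agree because $\delta_t^*\xi=\xi$. We add $P$ to the first formula in (\ref{3.4}), so that by (\ref{8.1}) the two formulas for $f$ agree. Now
\[
q_{in}=\OO\left(\rho^2(\rho^2/t)^{\nu/2}\right),\qquad q_{out}=\OO(\rho^{-\nu}),\qquad\beta=\OO(\rho^{-2}).
\]
The proof of Lemma \ref{lem3} gives (\ref{3.2}) with $(\rho^2/t)^{\nu/2}$ in place of $\rho^2/t$. It gives (\ref{3.3}) with the same bound for the metric, and with $f=\OO(\rho^{-2-\nu})$. Put $\eta=\min(\lambda_1,\frac14,\frac\nu2)$. Then $f\in\PP^{\eta,\eta+1}$, and the description of $L_0$ at the start of Section \ref{sect4} still holds. The proofs of Propositions \ref{prop1} and \ref{prop2}, Lemmas \ref{lem4}--\ref{lem6}, Theorem \ref{thm2} and Theorem \ref{thm3}(2) now apply as written. From (\ref{6.4}) and (P1), Theorem \ref{thm1} holds with any rate $\mu<\eta$.

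\subsection{The first eigenfunction}
The proof of Theorem \ref{thm3}(1) needs only that $\phi=p+O(|z|^2)$ near $x$, with $p$ pluriharmonic. Such a $p$ lifts smoothly to $U$, and (\ref{7.2}) then has the same properties as before. Group the terms in the expansion of $\phi$ by degree. Let $\phi'$ be the first group that is not pluriharmonic, let $m\ge0$ be its degree, and let $p$ be the sum of the earlier groups. Then $\triangle_{KE}(\phi-p)=-\lambda_1\phi$.

If $m<2$ then it follows that $\triangle_\CC\phi'=0$. By separation of variables, $\phi'$ has no logarithmic terms. However, a homogeneous harmonic function of degree in $[0,2)$ on a Calabi-Yau cone is pluriharmonic; see \cite[Section 3]{ConlonHein} and \cite[Theorem 2.14]{HeinSun}. So $m\ge2$. If $m=2$ then $\triangle_\CC\phi'$ is constant. In this case $\phi'$ is a multiple of $|z|^2$ plus a homogeneous harmonic function, again with no logarithmic terms. Hence $\phi-p=O(|z|^2)$. This proves Theorem \ref{thm4}. \qed

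\end{document}
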